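\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem*{thmmain}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathsf V}
\newcommand{\E}{\mathsf E}
\newcommand{\hyp}{\mathsf H^2}
\newcommand{\LL}{\mathsf L}
\newcommand{\W}{\mathsf W}
\newcommand{\SOTO}{\mathsf{SO}(2,1)}
\newcommand{\CP}{\mathcal C}
\newcommand{\HS}{\mathcal H}
\newcommand{\Op}{\mathcal L}
\newcommand{\GG}{\mathscr G}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title[Crooked fundamental domains]
{Crooked fundamental domains for all Margulis spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complete affine $3$-manifold whose fundamental group is
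not virtually solvable has a fundamental polyhedron bounded by disjoint
crooked planes. This proves the Crooked Plane Conjecture, with parabolic
holonomy allowed, and extends it to fundamental groups which are not finitely
generated. In finite rank we also decompose the space of proper affine
deformations into simplicial cones, indexed by the filling arc systems of the
associated hyperbolic surface. The surface may have cusps and may be
nonorientable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper a {\em Margulis spacetime\/} is a complete affine $3$-manifold
$M=\E/\Gamma$ such that $\Gamma$ is not virtually solvable. We do not assume
that $\Gamma$ is finitely generated. By \cite{FG,Mess}, $M$ carries a flat
Lorentzian metric, and its linear holonomy defines a noncompact complete
hyperbolic surface $S=\hyp/\Gamma$.

Margulis \cite{Margulis} found the first examples. Drumm \cite{Drumm} built
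others by pairing the faces of a polyhedron bounded by {\em crooked planes}.
Call $M$ {\em tame\/} if it arises in this way. The {\em Crooked Plane
Conjecture\/} of Drumm and Goldman (see \cite{DG,CDG2}), usually stated for
finitely generated groups, predicts that $M$ is always tame.

Charette, Drumm and Goldman proved this when $S$ is a three-holed sphere
\cite{CDG1} or a two-holed cross-surface \cite{CDG2}, and treated the
one-holed torus in \cite{CDG3}. Danciger, Gu\'eritaud and Kassel \cite{DGK2}
proved it whenever $S$ is convex cocompact. They have announced an extension
to finitely generated groups with parabolic elements. To our knowledge it has
not appeared, and \cite{Choi2} still treats that case as a conjecture; a
partial result is in \cite{Choi1}. The weaker assertion that $M$ is an open
handlebody is known for all finitely generated $\Gamma$
\cite{ChG,DGK1,ChDG}. We know of no earlier general result in infinite rank.

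We remove all hypotheses on $S$.

\begin{thmmain}
Every Margulis spacetime $\E/\Gamma$ is tame. Explicitly, there are a free
basis $(\gamma_i)_{i\in I}$ of $\Gamma$, finite or infinite, and a locally
finite family of pairwise disjoint closed crooked halfspaces $\HS_i^\pm$, such
that
$$
\gamma_i(\HS_i^-)=\E\setminus\mathsf{int}(\HS_i^+)
$$
and the $\Gamma$-translates of
$\E\setminus\bigcup_{i,\pm}\mathsf{int}(\HS_i^\pm)$ form a locally finite
tiling of $\E$.
\end{thmmain}

In \cite{CDG2} tameness comes with a description of the deformation space,
and this too extends. Let $\Gamma_0\subset\SOTO$ be the holonomy group of a
noncompact complete hyperbolic surface $S$ of finite type, with $\chi(S)<0$.
The proper affine deformations of $\Gamma_0$ form two opposite cones
$\mathsf{Proper}_\pm$ in $H^1(\Gamma_0,\V)$, where $\V$ is the space of
translations of $\E$. An {\em arc\/} of $S$ is a complete geodesic each of
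whose ends runs into a cusp or leaves the convex core at a right angle. A
finite set of disjoint simple arcs {\em fills\/} if it cuts $S$ into discs.
Choose on each simple arc $e$ a point interior to the convex core. The
infinitesimal strip along $e$ with this waist and unit width defines a class
$[u_e]\in H^1(\Gamma_0,\V)$ (see \S\ref{sec:strips}).

\begin{thm}\label{thm:cone}
$\mathsf{Proper}_+$ consists of the classes $\sum_{e\in\sigma}m_e[u_e]$, where
$\sigma$ fills and all $m_e>0$. The class determines $\sigma$ and the $m_e$.
\end{thm}

Without cusps this is contained in the main theorem of \cite{DGK2}. Our proof
is independent of that theorem, and of the properness criteria in
\cite{GLM,ChDG}.

The argument has two parts. In finite rank (\S\ref{sec:finite}) we encode a
system of strips by a function on a finite union of circles, one for each end
of $S$. We obtain this function by solving an obstacle problem, and the arcs
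appear as its contact set. The method allows the waist of each strip to depend
on the position of the resulting crooked plane.

In infinite rank we exhaust $\Gamma$ by finitely generated subgroups and pass
to a limit. The difficulty is that the wings of crooked planes can accumulate
even when their geodesics do not. In \S\ref{sec:estimates} we use the freedom
in the waists to prevent this, with estimates independent of the rank. The
fundamental domain is assembled in \S\ref{sec:domains}.

Several ideas are borrowed. Strip deformations are due to Thurston
\cite{Thurston}, and stem quadrants come from \cite{BCDG}. The dictionary
between strips and crooked planes is that of \cite{DGK2}, where a maximum
principle for longitudinal motions also appears. Monotone equivariant maps
$\hyp\to\E$ are a form of the vector fields of \cite{DGK1}. Panda
\cite{Panda} attaches lines of $\E$ to the spikes of a crowned surface, much as
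we attach them to ends.

\section{Flat Lorentz $3$-manifolds}

This section fixes notation and derives the one consequence of properness that
we need.

\subsection{Linear Lorentzian geometry}
Let $\V$ be an oriented vector space with an inner product of signature
$(+,+,-)$ and volume form $[\cdot,\cdot,\cdot]$. Points of $\hyp$ are
future-pointing unit timelike vectors, and ideal points are future-pointing
null rays. A bar denotes closure in $\hyp\cup\partial\hyp$. An element
$L\in\SOTO$ acts on $\hyp$ by whichever of $\pm L$ preserves the future cone.

If $x,y$ span a plane of signature $(+,-)$, define a unit spacelike vector
$n_{xy}$ and a linear functional $\omega_{xy}$ by
$$
\omega_{xy}(v)=v\cdot n_{xy}=\frac{[v,x,y]}{|x\wedge y|},\qquad
|x\wedge y|^2=(x\cdot y)^2-(x\cdot x)(y\cdot y).
$$
They depend only on the directed geodesic $g$ from $x$ to $y$, and we also
write $n_g$ and $\omega_g$. The {\em left\/} of $g$ is the side where
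$\omega_g>0$. For all $L\in\SOTO$, including those which reverse the
orientation of $\hyp$, we have $\omega_{Lg}(Lv)=\omega_g(v)$.

Let $A$ be a null vector, let $x\in g$, and let $\theta$ be the angle at $x$
between $g$ and the ray towards $A$. Then
\begin{equation}\label{eq:sine}
|\omega_g(A)|=|A\cdot x|\sin\theta=\inf_{y\in g}|A\cdot y|.
\end{equation}

\subsection{Margulis spacetimes}
Let $\E/\Gamma$ be a Margulis spacetime. If $\Gamma$ is finitely generated,
then it is free, and its linear part $\LL$ embeds it as a discrete subgroup of
$\SOTO$, for an inner product which is unique up to scale
\cite{FG,Mess} (see also \cite[\S1.1]{DGK2}).

In general $\Gamma$ is countable and contains a free group $\Gamma_1$ of rank
two \cite{Tits}. Applying the above to the finitely generated subgroups
containing $\Gamma_1$ shows that $\Gamma$ is torsion-free and that $\LL$ embeds
it in $\SOTO$. The image is discrete, because a nonelementary group of
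M\"obius transformations is discrete when its two-generator subgroups are
\cite{Jorgensen}.

Let $\Omega\subset\hyp$ be the interior of the convex hull of the limit set
$\Lambda$. A geodesic meeting $\Omega$ has limit points strictly on both of
its sides. Recall that the pairs of fixed points of hyperbolic elements are
dense in $\Lambda\times\Lambda$.

Choose an origin to identify $\E$ with $\V$, and write
$\gamma(p)=\LL(\gamma)p+u(\gamma)$. If $\gamma$ is hyperbolic (a transvection
or glide-reflection) with directed axis $g$, its {\em Margulis invariant\/} is
$$
\alpha(\gamma)=\omega_g\big(\gamma(p)-p\big),
$$
which is independent of $p$. The Opposite Sign Lemma \cite{Margulis} says that
for a proper action these numbers are all positive or all negative. We orient
$\V$ so that they are positive. This also fixes the handedness of our crooked
planes.

\subsection{Growth of the cocycle}
The next lemma is a variation on Margulis's argument.

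\begin{lemma}\label{lem:growth}
Let $Z\subset\Omega$ be compact. Then
$\omega_{x,\gamma y}\big(u(\gamma)\big)\to+\infty$ as $\gamma$ leaves the
finite subsets of $\Gamma$, uniformly for $x,y\in Z$.
\end{lemma}

\begin{proof}
Otherwise there are distinct $\gamma_k$ and points $x_k,y_k\in Z$ such that
$D_k=\omega_{g_k}(u(\gamma_k))$ is bounded above, where $g_k$ runs from $x_k$
to $\gamma_ky_k$. Pass to a subsequence so that $x_k$ and $y_k$ converge,
$\gamma_ky_k\to\zeta^+$ and $\gamma_k^{-1}x_k\to\zeta^-$. Then $g_k$ tends to
a geodesic $g$ ending at $\zeta^+$, and $\gamma_k^{-1}g_k$ tends to a geodesic
$g'$ starting at $\zeta^-$. Both meet $\Omega$.

Let $e_k$ and $e_k'$ be the null vectors at the start of $g_k$ and at the end
of $\gamma_k^{-1}g_k$, with $e_k\cdot x_k=e_k'\cdot y_k=-1$. They converge to
null vectors $e$ and $e'$. Write
$$
u(\gamma_k)=D_kn_{g_k}+a_ke_k+b_k\LL(\gamma_k)e'_k .
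$$
Then $\gamma_k(-b_ke_k')=D_kn_{g_k}+a_ke_k$, so properness forces
$R_k=|D_k|+|a_k|+|b_k|\to\infty$. We may assume
$(D_k,a_k,b_k)/R_k\to(D,a,b)\ne0$, with $D\le0$.

Let $\delta\in\Gamma$ satisfy $\delta\zeta^+\neq\zeta^-$. For large $k$ the
element $\gamma_k\delta$ is hyperbolic. Its axis $f_k$ tends to the geodesic
$f$ from $\delta^{-1}\zeta^-$ to $\zeta^+$, and $\gamma_k^{-1}f_k$ tends to
the geodesic $f'$ from $\zeta^-$ to $\delta\zeta^+$. Now
$$
0<\alpha(\gamma_k\delta)=\omega_{f_k}\big(u(\gamma_k)\big)
+\omega_{\gamma_k^{-1}f_k}\big(u(\delta)\big),
$$
and the last term is bounded. Also $n_f\cdot n_g=1$, as $f$ and $g$ have the
same end. Dividing by $R_k$ gives
$$
D+a\,\omega_f(e)+b\,\omega_{f'}(e')\ge0 .
$$
The sign of $\omega_f(e)$ records the side of $g$ containing
$\delta^{-1}\zeta^-$, and the sign of $\omega_{f'}(e')$ records the side of
$g'$ containing $\delta\zeta^+$. High powers of hyperbolic elements realize
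all four pairs of sides. Hence $D=a=b=0$, a contradiction.
\end{proof}

Replacing $u(\gamma)$ by $\gamma(p')-p$, with $p,p'$ bounded, changes the
quantity in the lemma by a bounded amount.

\section{Strip systems}\label{sec:strips}

Here we define strips, and show that a filling system of them yields a tiling
of $\E$. The facts we use about crooked planes $\CP(\ell,p)$ and crooked
halfspaces $\HS(h,p)$ are in the Appendix.

\subsection{Stem vectors}
Let $\ell$ be a geodesic, crossed from the open halfplane $h^-$ to the open
halfplane $h^+$. A {\em stem vector\/} for this crossing is a vector $v=A-B$,
where $A$ and $B$ are future-pointing null vectors at the left and right ends
of $\ell$. Its {\em width\/} is $\sqrt{v\cdot v}$, and its {\em waist\/} is the
point of $\ell$ orthogonal to $v$. The vector $-v$ is a stem vector for the
opposite crossing, and these notions are $\SOTO$-equivariant. For distinct
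$x\in\overline{h^-}$ and $y\in\overline{h^+}$,
\begin{equation}\label{eq:positive}
\omega_{xy}(v)=|\omega_{xy}(A)|+|\omega_{xy}(B)|\ge0,
\end{equation}
with equality to zero only if $x,y\in\overline\ell$.

\subsection{Arcs}
Until the end of \S\ref{sec:finite}, $\Gamma$ is finitely generated. To each
lift of an end of $S$ attach a vector $\xi$ as follows. For a cusp, $\xi$ is a
future-pointing null vector at the parabolic point, scaled equivariantly. For
a funnel, $\xi$ is the unit normal to the corresponding geodesic of
$\partial\Omega$, with $\xi\cdot x<0$ on $\Omega$. Let $P$ be the set of these
vectors. The group acts on $P$ by the same matrices $\pm\LL(\gamma)$ as on
$\hyp$.

Distinct $\xi,\eta\in P$ span a plane of signature $(+,-)$, and
$\xi\cdot\eta<0\le\xi\cdot\xi$. Thus $P$ is in strictly convex position in the
Klein chart centered at a point of $\Omega$. The geodesic $\eta\xi$ consists
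of positive combinations of $\xi$ and $\eta$. These geodesics are the lifts of
the arcs of $S$, and we call them arcs too. If $\xi$ is on the left, the stem
vectors of $\eta\xi$ with waist in $\Omega$ are the vectors $a\xi-b\eta$ with
$a,b>0$.

\begin{defn}
A {\em strip system\/} consists of the lifts ({\em leaves\/}) of a filling set
of arcs, and an equivariant map $\phi$ from the complementary regions
({\em tiles\/}) to $\E$, such that $\phi(T')-\phi(T)$ is a stem vector for the
crossing from $T$ to any adjacent tile $T'$. The {\em vertex\/} of the leaf
$\ell$ between them is $p_\ell=\frac12\big(\phi(T)+\phi(T')\big)$.
\end{defn}

We write $\phi(x)=\phi(T)$ for $x\in T$. Conversely, start with the linear
group alone, a set of disjoint simple arcs, and equivariant stem vectors on
their lifts. Summing jumps defines $\phi$ up to a constant, and $\phi$ is
equivariant for the cocycle
$u(\gamma)=\phi(\gamma T)-\LL(\gamma)\phi(T)$. A single arc $e$ of unit width
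gives the class $[u_e]$ of the Introduction.

\subsection{Strip systems are tame}
The following is a form of Drumm's theorem \cite{Drumm}. Properness is not
assumed in it.

\begin{prop}\label{prop:drumm}
For any strip system the crooked planes $\CP(\ell,p_\ell)$ are pairwise
disjoint and locally finite, and $\Gamma$ permutes their complementary
components freely. In particular $\Gamma$ acts properly on $\E$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:disjoint} the planes are disjoint, and their halfspaces are
nested in the same way as the corresponding halfplanes.

Fix a point $o$ in a tile and a compact set $K\subset\E$. Let $h$ be the side
of a leaf $\ell$ away from $o$, and suppose $\HS(h,p_\ell)$ meets $K$. By
\eqref{eq:halfspace} some $z\in\overline h$ satisfies
$\omega_{oz}(p_\ell-\phi(o))\le C$, with $C$ independent of $\ell$. Here
$p_\ell-\phi(o)=v_1+\dots+v_{k-1}+\frac12v_k$, where the $v_j$ are the stem
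vectors of the leaves from $o$ to $\ell$.

The four null components of $v_j$ and $v_{j+1}$ span $\V$, and there are
finitely many such pairs modulo $\Gamma$. As unit spacelike vectors do not
accumulate at $0$, \eqref{eq:positive} gives
$\omega_{oz}(v_j+v_{j+1})\ge\epsilon$ for a fixed $\epsilon>0$. So $k$ is
bounded. Tiles have finitely many sides, so only finitely many of these
halfspaces meet $K$. The complementary components therefore correspond
equivariantly to the tiles, which have trivial stabilizers.
\end{proof}

\section{The deformation space in finite rank}\label{sec:finite}

We now produce a strip system from a proper action. A {\em waist rule\/}
assigns equivariantly, to each arc $\ell$ and each $p\in\E$, a nonempty closed
segment $I(\ell,p)\subset\ell$. For fixed $\ell$ we require that these segments
lie in one compact segment $I_\ell\subset\Omega$, and that
$p\mapsto I(\ell,p)$ have closed graph.

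\begin{thm}\label{thm:exist}
Let $\E/\Gamma$ be a Margulis spacetime with $\Gamma$ finitely generated. For
every waist rule there is a strip system in which the waist of each leaf
$\ell$ lies in $I(\ell,p_\ell)$.
\end{thm}

\subsection{Functions at the ends}
Fix $\xi\in P$ and put $\kappa=\xi\cdot\xi\in\{0,1\}$. The geodesics directed
towards $\xi$ form a family $g_s$, $s\in\R$, with normals $n_s$ and
functionals $\omega_s$. For a funnel let $s$ be arclength on the boundary
geodesic, and for a cusp let $n_s=n_0-s\xi$. In both cases $s$ increases in
the direction which keeps $\xi$ on the left. Then
\begin{equation}\label{eq:pencil}
\omega_s''=\kappa\,\omega_s,\qquad n_s\cdot n_{t}\ge1,\qquad
\omega_s'>0\text{ on }g_s,
\end{equation}
and $\omega_s,\omega_s'$ form a basis of the annihilator of $\xi$.

Put $\Op F=-F''+\kappa F$. The solutions of $\Op F=0$ on an interval are the
functions $\omega_s(p)$, with $p\in\E$ unique modulo $\R\xi$. If $F$ is
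continuous and $p$ jumps by $v$ at $s$, then $\Op F$ has an atom of mass
$-\omega_s'(v)$ there. For $g_s=\eta\xi$ and $v=a\xi-b\eta$, this mass is a
fixed positive multiple of $b$. Likewise the mass at the end $\eta$ is a fixed
positive multiple of $a$. So stem vectors with waist in $\Omega$ correspond to
pairs of positive masses, whose ratio depends only on the waist, and
continuously.

A {\em profile\/} is a family $F=(F_\xi)_{\xi\in P}$ of continuous functions
on these pencils such that
$$
F_{\gamma\xi}(\gamma g)=F_\xi(g)+\omega_{\gamma g}\big(u(\gamma)\big).
$$
Modulo $\Gamma$ the pencils become finitely many circles $Y_j$, one for each
end of $S$. The difference of two profiles is a function on these circles, and
$\Op F$ is a distribution on them. Write $F_\xi(\eta)$ for the value of
$F_\xi$ on the arc from $\eta$ to $\xi$. Then
$$
D(\xi,\eta)=F_\xi(\eta)+F_\eta(\xi)
$$
is a $\Gamma$-invariant function of the unoriented arc.

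Solving a linear differential equation on each circle gives a smooth profile
$F^0$ such that $\Op F^0$ vanishes on the funnel circles and is constant on the
cusp circles. Let $c_j$ be its integral over the cusp circle $Y_j$, and let
$D^0$ be the associated function of arcs.

\begin{lemma}\label{lem:reference}
$D^0\to+\infty$ on the set of arcs modulo $\Gamma$, and every $c_j$ is
positive.
\end{lemma}

\begin{proof}
Cut off the ends of $S$ by disjoint horocycles and equidistant curves inside
$\Omega/\Gamma$. Lift each curve to a compact segment, and let $Z$ be the
union of these segments. After translation, an arc $\eta\xi$ crosses the curve
around $\eta$ at a point $x$ of the chosen segment, and then the curve around
$\xi$ at the translate $\gamma y$ of such a point. By equivariance,
$D^0(\xi,\eta)=\omega_{x,\gamma y}(u(\gamma))+O(1)$. Each $\gamma$ arises from
finitely many arcs, so Lemma~\ref{lem:growth} gives the first claim.

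At a cusp $\xi$, let $c$ be the constant value of $\Op F^0$. Choose a smooth
curve $p(s)$ in $\E$, equivariant under the stabilizer of $\xi$, with
$\omega_s(p)=F^0_\xi$ and $\omega_s'(p)=(F^0_\xi)'$. Differentiating gives
$\omega_s(p')=0$ and $\omega_s'(p')=-c$. Hence
$$
p'(s)=a(s)\,\xi-c\,\eta(s),
$$
where $a$ is periodic and $\eta(s)$ is the future-pointing null vector at the
start of $g_s$ with $\omega_s'(\eta(s))=1$.

Let $g$ join the points of parameters $0$ and $T$ on a horocycle about $\xi$ in
$\Omega$. Then $\omega_g(\xi)=O(1/T)$, and $\omega_g(\eta(s))<0$ for
$0\le s\le T$. If $c\le0$, then $\omega_g(p(T)-p(0))$ is bounded above. For $T$
a large multiple of the period, this contradicts Lemma~\ref{lem:growth}.
\end{proof}

\subsection{The obstacle problem}
Given a piecewise smooth profile $F$ and an arc $e=\eta\xi$, define
$p_e\in\E$ by three independent linear conditions. At each of the two ends,
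$\omega_s'(p_e)$ is the mean of the one-sided derivatives of $F$; and
$\omega_{\eta\xi}(p_e)=\frac12\big(F_\xi(\eta)-F_\eta(\xi)\big)$. This
definition is equivariant.

\begin{lemma}\label{lem:obstacle}
There are a profile $F$ and finitely many orbits of arcs, called {\em active},
such that:
\begin{itemize}
\item $D\ge0$ on all arcs, and $D=0$ on active arcs;
\item $\Op F$ is a sum of positive atoms, one at each end of each active arc;
\item the two masses of an active arc $e$ are those of a stem vector with
waist in $I(e,p_e)$.
\end{itemize}
\end{lemma}

\begin{proof}
On a funnel circle let $G_j>0$ solve $\Op G_j=\delta_0$. On a cusp circle of
length $L_j$ let $G_j\ge0$ solve $\Op G_j=\delta_0-1/L_j$. These functions are
continuous. For each cusp choose an arc $e_j$ of $S$ with both ends there, and
fix $C_0\ge0$ with
$$
D^0(e_j)+2c_j\max G_j\le 2C_0\qquad\text{for all cusps } j.
$$
Let $\mathscr E$ be a finite set of arcs of $S$ containing the $e_j$ and all
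arcs with $D^0\le2C_0$. Let $R$ be large.

Take variables $m_e\in[0,R]$ and $w_e\in I_e$ for $e\in\mathscr E$, and
$h_j\in[-R,R]$ for each cusp. Put $h_j=0$ for funnels. Divide the mass $m_e$
between the ends of $e$ in the ratio given by the waist $w_e$. This defines a
measure $\mu_j$ on $Y_j$, of total mass $|\mu_j|$. Set
$$
F=F^0+h_j+G_j*\mu_j\quad\text{on } Y_j .
$$
Then $D(e)$ and $p_e$ are continuous in the variables. Consider the
correspondence
$$
m_e\mapsto m_e-D(e),\qquad h_j\mapsto h_j+|\mu_j|-c_j,\qquad
w_e\mapsto I(e,p_e),
$$
with the first two expressions truncated to $[0,R]$ and $[-R,R]$. It is a
self-correspondence of a compact convex set, with closed graph and nonempty
convex values. By Kakutani's theorem \cite{Kakutani} it has a fixed point. There
$w_e\in I(e,p_e)$ and
\begin{align*}
m_e>0&\Rightarrow D(e)\le0, & m_e<R&\Rightarrow D(e)\ge0,\\
h_j>-R&\Rightarrow|\mu_j|\ge c_j, & h_j<R&\Rightarrow|\mu_j|\le c_j .
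\end{align*}

We show that the bounds $\pm R$ are not attained. If $h_j<R$ at a cusp, then
$m_{e_j}\le|\mu_j|\le c_j<R$, so $0\le D(e_j)\le2C_0+2h_j$. Thus always
$h_j\ge-C_0$, and $F\ge F^0-C_0$. In particular $D>0$ outside $\mathscr E$.

At a cusp we now have $|\mu_j|\ge c_j>0$, so some arc $e$ ending there has
$m_e>0$. Then $0\ge D(e)\ge\min D^0+h_j-C_0$. For large $R$ this gives $h_j<R$,
and so $|\mu_j|=c_j$. Hence $\Op F=\mu_j$ on every circle.

Finally suppose $m_e=R$. One end of $e$ has mass at least $R/2$, so for large
$R$ it lies on a funnel circle $Y_j$. Then
$D(e)\ge\min D^0-C_0+\frac R2\min G_j>0$, which is impossible. So $D\ge0$ on
$\mathscr E$. Declare $e$ active when $m_e>0$.
\end{proof}

\subsection{The contact set}
Fix $F$ as in Lemma~\ref{lem:obstacle}.

\begin{lemma}
Active arcs do not cross.
\end{lemma}

\begin{proof}
The function $\hat F_\xi(x)=|x\wedge\xi|\,F_\xi(x)$ is defined on the image of
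the future cone in $\V/\R\xi$. Between atoms it has the form $[p,x,\xi]$. The
atoms are positive, so $\hat F_\xi$ is concave, with a strict bend at each
active arc.

Suppose active arcs $ac$ and $bd$ cross. Rescale the four vectors by positive
numbers so that $a+c=b+d$. Since $c\equiv b+d$ modulo $a$, we have
$\hat F_a(c)>\hat F_a(b)+\hat F_a(d)$, and similarly at $b,c,d$. Put
$\hat D(x,y)=|x\wedge y|\,D(x,y)$ and add the four inequalities:
$$
0=\hat D(a,c)+\hat D(b,d)>\hat D(a,b)+\hat D(b,c)+\hat D(c,d)+\hat D(d,a).
$$
This contradicts $D\ge0$.
\end{proof}

Regarding the ends of $S$ as punctures, extend the active arcs to an ideal
triangulation. It lifts to an invariant triangulation $\tau$ with vertex set
$P$. The active arcs cut $\tau$ into convex {\em regions}. If $x$ is a vertex
of a region $U$, then on the corner of $U$ at $x$ we have
$F_x=\omega_s(p_x)$ for some $p_x\in\E$, unique modulo $\R x$.

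\begin{lemma}\label{lem:rigid}
Every region $U$ is a finite polygon, and one point $\phi(U)\in\E$ serves as
$p_x$ for all its vertices $x$.
\end{lemma}

\begin{proof}
For vertices $x,y$ of $U$ we have $D(x,y)=\omega_{xy}(p_y-p_x)$. Fix a vertex
$\xi$, and order the others by $x<y$ if $[\xi,x,y]>0$. Put $d(x)=D(\xi,x)\ge0$,
and define $\psi(x)$ by
$$
p_x-p_\xi\equiv\psi(x)\,\xi+d(x)\,n_{\xi x}\pmod{\R x}.
$$
Then for $x<y$,
\begin{equation}\label{eq:fan}
D(x,y)=\omega_{xy}(\xi)\big(\psi(y)-\psi(x)\big)+k\,d(x)+k'd(y).
\end{equation}
Here $\omega_{xy}(\xi)>0$, and $k=n_{yx}\cdot n_{\xi x}$ and
$k'=n_{xy}\cdot n_{\xi y}$ are at least $1$ by \eqref{eq:pencil}.

Let $C$ be the maximum of $D$ on the edges of $\tau$. Call an edge $x<y$ of
$\tau$ in $U$ {\em final\/} if it is active or if $\max(d(x),d(y))>C$. By
\eqref{eq:fan}, a final edge has $\psi(y)\le\psi(x)$. Equality forces the edge
to be active and $d(x)=d(y)=0$.

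Any two neighbors of $\xi$ in $U$ are joined by an increasing path of final
edges. Indeed, start with the path in the link of $\xi$. An edge $x<y$ which is
not final is not active, so it bounds a triangle $x<z<y$ in $U$. Replace it by
the other two sides, and repeat. By Lemma~\ref{lem:reference}, only finitely
many vertices between the two neighbors have $d\le C$. So the process stops.

Suppose no active arc ends at $\xi$. Then $\xi$ belongs to a funnel, because
the $c_j$ are positive. Let $\gamma$ generate its stabilizer, with
$x<\gamma x$. It preserves $U$ and the line $p_\xi+\R\xi$, which it translates
by $\alpha(\gamma)\xi$. Hence
$\psi(\gamma x)=\psi(x)+\alpha(\gamma)>\psi(x)$. For a neighbor $x$ of $\xi$,
this contradicts the existence of a path of final edges.

So the corner of $U$ at $\xi$ lies between two active arcs $\xi x_0$ and
$\xi x_r$. Take a path $x_0<\dots<x_r$ of final edges. As $d(x_0)=d(x_r)=0$ and
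$D(x_0,x_r)\ge0$, \eqref{eq:fan} gives $\psi(x_r)\ge\psi(x_0)$. Thus equality
holds along every edge of the path. These edges are therefore active, and $U$
is the polygon $\xi x_0\dots x_r$. Moreover $d=0$ and $\psi$ is constant on the
$x_i$. Take $\phi(U)=p_\xi+\psi\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Finite polygons have trivial stabilizers, so the active arcs fill. The point
$\phi(U)$ is unique, so $\phi$ is equivariant. By continuity of $F$, its jump
across an active arc $e=\eta\xi$ lies in the span of $\xi$ and $\eta$. The two
masses of $e$ then identify the jump as a stem vector with waist in
$I(e,p_e)$. By its definition, $p_e$ is the midpoint of the two adjacent
values of $\phi$.
\end{proof}

\subsection{Coordinates for the deformation space}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
A filling system with positive widths gives a proper action by
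Proposition~\ref{prop:drumm}. Its Margulis invariants are positive by
\eqref{eq:positive}. The converse is Theorem~\ref{thm:exist} for a rule which
ignores $p$.

For uniqueness, take two strip systems with the prescribed waists and the same
cocycle. Each defines a profile by $F_\xi(g)=\omega_g(\phi(T))$, where $T$ is
a tile whose closure contains the end of $g$. By \eqref{eq:positive}, $D\ge0$,
with equality on leaves. Call the profiles $F,F'$, and put $\mu=\Op F$,
$\mu'=\Op F'$ and $f=F-F'$. Suppose $C=\max|f|>0$.

Let $s$ be a point with $f(s)=C$. If $\mu\{s\}>\mu'\{s\}$, then the arc $e$ at
$s$ is wider in the first system. So $D(e)=0\le D'(e)$, and $f=-C$ at the other
end of $e$. But $\mu-\mu'$ has a positive atom there too, which is impossible
at a minimum of $f$. Hence $f''\ge\kappa f\ge0$ near $s$. It follows that $f$
is constant on this circle, that $\kappa=0$, and that $\mu=\mu'$ on the circle.
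By symmetry the same holds where $f=-C$.

A leaf ending on such a circle belongs to both systems, so $|f|=C$ at its other
end. The leaves connect all the ends of $S$. Hence $\mu=\mu'$ everywhere.
\end{proof}

\section{Estimates independent of the rank}\label{sec:estimates}

Now let $\E/\Gamma$ be any Margulis spacetime. Exhaust $\Gamma$ by finitely
generated nonabelian subgroups $\Gamma_1\subset\Gamma_2\subset\cdots$. We
choose a strip system for each of them, with bounds which survive in the
limit.

Choose $o$ in the interior of the convex hull of the limit set of $\Gamma_1$,
on no arc of any $\Gamma_n$. Fix $\rho>0$ such that the closed $\rho$-ball
about $o$ lies in $\Omega$. For $x=\gamma o$ write $u_x=u(\gamma)$.

\subsection{Choosing the waists}
Let $\ell$ be a directed arc of $\Gamma_n$. Let $t$ be arclength on $\ell$,
extended to $\overline{\hyp}$ by orthogonal projection. Let $X(\ell)$ be the
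set of points of $\Gamma_no$ within distance $n$ of $\ell$. It is finite,
since $\ell$ projects to a proper line in $\hyp/\Gamma_n$. For $x\in X(\ell)$
and $p\in\E$ put
$$
c_x^\pm(\ell,p)=\min\big\{\omega_{xz}(p-u_x)\ :\ z\in\overline\ell,\
\pm\big(t(z)-t(x)\big)\ge0\big\}.
$$
These are continuous in $p$. In view of \eqref{eq:halfspace}, they measure how
far the two halves of $\CP(\ell,p)$ stay from $u_x$.

If $X(\ell)$ is empty, prescribe any waist interior to the convex core,
equivariantly. Otherwise let $I(\ell,p)$ consist of the $w\in\ell$ such that,
with $x,y$ ranging over $X(\ell)$:
\begin{enumerate}
\item[(R$^+$)] if $t(x)<t(w)$, then some $y$ has $t(y)\ge t(w)$ and
$c_y^-\le c_x^+$;
\item[(R$^-$)] if $t(y)>t(w)$, then some $x$ has $t(x)\le t(w)$ and
$c_x^+\le c_y^-$.
\end{enumerate}
Reversing $\ell$ exchanges the two conditions, and both are closed in $(p,w)$.
The first holds on a lower half-line and fails for $t(w)>\max t(X(\ell))$. The
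second holds on an upper half-line and fails for $t(w)<\min t(X(\ell))$. A
point $x$ violating (R$^+$) serves as a witness for (R$^-$), so the two
half-lines cover $\ell$, and hence meet. The projection of $X(\ell)$ to $\ell$
is interior to the convex core of $\Gamma_n$, because $\ell$ leaves the core
orthogonally. Thus $I$ is a waist rule.

Theorem~\ref{thm:exist} gives a strip system $\phi_n$ for $\Gamma_n$ obeying
this rule. Call its leaves the {\em $n$-leaves}. For an $n$-leaf write
$c_x^\pm(\ell)=c^\pm_x(\ell,p_\ell)$.

In this section $A_\ell$ and $B_\ell$ denote the null components of the stem
vector at the positive and negative ends of $\ell$, and $w_\ell$ is the waist.
For every $x\in\hyp$,
\begin{equation}\label{eq:ratio}
|A_\ell\cdot x|=e^{2(t(w_\ell)-t(x))}\,|B_\ell\cdot x| .
\end{equation}

\subsection{Local bounds}

\begin{lemma}\label{lem:local}
Let $Z\subset\Omega$ be compact. The sum of
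$|A_\ell\cdot o|+|B_\ell\cdot o|$ over the $n$-leaves meeting $Z$, and the
values of $\phi_n$ on $Z$, are bounded independently of $n$.
\end{lemma}

\begin{proof}
A geodesic meeting $Z$ crosses the axis $g$ of some $\gamma\in\Gamma$. All
nearby geodesics cross one fundamental segment of $g$, and their ends stay away
from those of $g$. By \eqref{eq:sine} and \eqref{eq:positive}, their stem
vectors satisfy $|A\cdot o|+|B\cdot o|\le C\omega_g(v)$. Once
$\gamma\in\Gamma_n$, the sum of $\omega_g(v)$ over the $n$-leaves crossing a
half-open fundamental segment is $\alpha(\gamma)$. The geodesics meeting $Z$
form a compact set, so the first bound follows.

Hence $\phi_n(x)-\phi_n(o)$ is bounded on compact subsets of $\Omega$. In
particular $\gamma\phi_n(o)-\phi_n(o)$ is bounded for each generator $\gamma$
of $\Gamma_1$. As $\LL(\Gamma_1)$ fixes no nonzero vector, $\phi_n(o)$ is
bounded.
\end{proof}

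From now on the constants in $O(\cdot)$ and $\asymp$ depend only on $\rho$ and
on these bounds for the $\rho$-ball about $o$.

Let $x\in\Gamma_no$, let $\ell$ be an $n$-leaf, and let $z\in\overline\ell$.
Then
\begin{equation}\label{eq:cost}
\omega_{xz}(p_\ell-u_x)=\omega_{xz}\big(\phi_n(x)-u_x\big)
+\sum_{\ell'}\big(|\omega_{xz}(A_{\ell'})|+|\omega_{xz}(B_{\ell'})|\big).
\end{equation}
The sum runs over the leaves separating $x$ from $\ell$, together with $\ell$
itself, which has weight $\frac12$. The first term is $O(1)$. By
\eqref{eq:sine}, so is the total contribution of the leaves within distance
$\rho$ of $x$. Along a fixed ray from $x$, the left side of \eqref{eq:cost} is
nondecreasing from one leaf to the next.

\subsection{A maximum principle}
For $N\ge1$ let $Q_n(N)$ be the largest of $0$ and the numbers $t(y)-t(x)$,
where $\ell$ is a directed $n$-leaf and $x,y\in X(\ell)$ satisfy
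$c_x^+(\ell)\le N$ and $c_y^-(\ell)\le N$. There are finitely many such triples
modulo $\Gamma_n$. Condition (R$^+$) gives
\begin{equation}\label{eq:waistbound}
x\in X(\ell),\ \ c_x^+(\ell)\le N\quad\Longrightarrow\quad
t(w_\ell)\le t(x)+Q_n(N).
\end{equation}

\begin{prop}\label{prop:max}
$Q(N)=\sup_nQ_n(N)$ is finite.
\end{prop}

\begin{proof}
Let $\ell,x,y$ realize $Q=Q_n(N)$, and assume $Q\ge1$. We show that
\begin{equation}\label{eq:loop}
\omega_{xy}\big(\phi_n(y)-\phi_n(x)\big)=O(N).
\end{equation}
Lemma~\ref{lem:growth} then bounds the distance from $x$ to $y$, and hence $Q$,
independently of $n$.

A leaf separating $x$ from $y$ equals $\ell$, or separates $\ell$ from $x$ or
from $y$. By symmetry it suffices to bound the sum of
$|\omega_{xy}(A)|+|\omega_{xy}(B)|$ over $\ell$ and the leaves separating it
from $x$. Discard those within distance $\rho$ of $x$, and call the rest
$\ell_1,\dots,\ell_r=\ell$, in order from $x$.

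\smallskip\noindent{\bf Step 1: coordinates.}
Let $z\in\overline\ell$ realize $c_x^+(\ell)$. Use the upper halfplane, with
$x=\ii$ and the ray from $x$ through $z$ pointing vertically upward. The ends
of $\ell_j$ are $-a_j\in[-\infty,0)$ and $b_j>0$. Direct $\ell_j$ towards
$-a_j$, with coordinate $t_j$. After a reflection this agrees with the given
direction of $\ell$.

Put $a=a_r$ and $b=b_r$. Then $a_j\le a$ and $b_j\le b$, and all these numbers
are bounded below in terms of $\rho$. The ray meets $\overline{\ell_j}$ in the
half $t_j\ge t_j(x)$ exactly when $a_j\ge b_j$. In particular $a\ge b$.

Write $A_j,B_j$ for the null components, and put $J_j=|A_j\cdot x|$ and
$J_j'=|B_j\cdot x|$. Seen from $x$, the ends of $\ell_j$ make angles
$2\arctan(1/a_j)$ and $2\arctan(1/b_j)$ with the ray. So \eqref{eq:sine} and
\eqref{eq:cost} give
\begin{equation}\label{eq:cheap}
\sum_j\big(J_j/a_j+J_j'/b_j\big)=O(N).
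\end{equation}

Let $d$ be the distance from $x$ to $\ell$. The sine of half the visual angle
of $\ell$ is $1/\cosh d$, so $1/\cosh d\le2/b$. The halfplane $t\ge t(x)+Q$
lies at a distance $d'$ from $x$ with $\sinh d'=\cosh d\,\sinh Q$. Its visual
angle is therefore $O(1/H)$, where
$$
H=b\,e^{Q}.
$$
Its closure contains $y$ and $-a$. Hence the angles at $x$ from $y$ to the ends
of $\ell_j$ are $O(1/a_j+1/H)$ and $O(1/b_j)$. By \eqref{eq:sine} and
\eqref{eq:cheap}, it remains to prove
\begin{equation}\label{eq:goal}
\sum_jJ_j=O(NH).
\end{equation}

\smallskip\noindent{\bf Step 2: unbalanced leaves.}
Let $M$ be a large constant, to be chosen in terms of $\rho$. By
\eqref{eq:cheap}, the indices with $a_j\le MH$ or $J_j\le M^2J_j'$ contribute
$O(M^2NH)$. Call the other indices {\em unbalanced}.

If $j$ is unbalanced, then $a_j\ge b_j$ and $x\in X(\ell_j)$. Monotonicity
along the ray gives $c_x^+(\ell_j)\le N$. By \eqref{eq:ratio}, the waist of
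$\ell_j$ has coordinate greater than $t_j(x)+\log M$. So (R$^+$) provides
$y_j\in X(\ell_j)$ with $c^-_{y_j}(\ell_j)\le N$ and
$$
\log M\le q_j:=t_j(y_j)-t_j(x)\le Q.
$$
The upper bound is where the maximality of $Q$ is used. Let
$z_j\in\overline{\ell_j}$ realize $c^-_{y_j}(\ell_j)$, so that
$t_j(z_j)\le t_j(y_j)$.

Up to an additive constant, $t_j(\zeta)$ is the logarithm of
$|\zeta-b_j|/|1+\zeta/a_j|$. Thus
$$
\frac{|\zeta-b_j|}{|1+\zeta/a_j|}\asymp b_j\,e^{t_j(\zeta)-t_j(x)} .
$$
We have $Mb_j\le b_je^{q_j}\le H<a_j/M$, whereas the left side is at least
$a_j/6$ when $|\zeta|\ge a_j/2$. For large $M$ it follows that
$$
|y_j|\asymp b_je^{q_j},\qquad |z_j|=O(|y_j|),
$$
with constants independent of $M$.

\smallskip\noindent{\bf Step 3: summing over scales.}
Let $S_m$ be the set of unbalanced $j$ with $2^m\le|y_j|<2^{m+1}$. It is empty
unless $2^m=O(H)$. So \eqref{eq:goal} follows from
\begin{equation}\label{eq:scale}
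\sum_{k\in S_m}J_k=O(2^mN).
\end{equation}
For $k\in S_m$ we have $b_k=O(2^m/M)$ and $2^m=O(a_k/M)$. Fix a constant $C$.
If $M$ is large, then in the disc $|\zeta|\le C2^m$ the leaf $\ell_k$ is within
Euclidean distance $O(C^22^m/M)$ of the imaginary axis, and in this disc
\begin{equation}\label{eq:horo}
|A_k\cdot\zeta|=J_k\,\frac{|\zeta+a_k|^2}{(1+a_k^2)\operatorname{Im}\zeta}
\ge\frac{J_k}{2C\,2^m}.
\end{equation}
Below, $C$ depends only on $\rho$, and $M$ is chosen after $C$.

Suppose first that some $y_j$, $j\in S_m$, is within hyperbolic distance
$\rho/2$ of the imaginary axis. Then every $\ell_k$, $k\in S_m$, passes within
$\rho$ of $y_j$. Lemma~\ref{lem:local} and equivariance give
$\sum_{k\in S_m}|A_k\cdot y_j|=O(1)$, and \eqref{eq:horo} gives
\eqref{eq:scale}.

Otherwise $|\operatorname{Re}y_j|\ge2^m\tanh(\rho/2)$ for all $j\in S_m$. For
large $M$, the real part of $z_j$ is less than half of this bound in absolute
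value. Since $|y_j|$ and $|z_j|$ are $O(2^m)$, the whole geodesic $y_jz_j$ lies
in a disc $|\zeta|\le C2^m$. By \eqref{eq:sine} and \eqref{eq:horo},
$$
J_k=O\big(2^m|\omega_{y_jz_j}(A_k)|\big)\qquad\text{for all } j,k\in S_m .
$$
If $\operatorname{Re}y_j>0$, then each $\ell_k$ with $k\in S_m$ and $k>j$
separates $y_j$ from $\ell_j$. Apply \eqref{eq:cost} to $y_j$, $\ell_j$ and
$z_j$. It shows that the $J_k$ with $k\in S_m$ and $k\ge j$ sum to $O(2^mN)$.
If $\operatorname{Re}y_j<0$, the same holds for $k\le j$. The least $j$ of the
first kind and the greatest $j$ of the second kind together account for all of
$S_m$. This proves \eqref{eq:scale}.
\end{proof}

If $h$ is an open halfplane bounded by an $n$-leaf, write $p(h)$ for the value
of $\phi_n$ on the tile of $h$ adjacent to that leaf.

\begin{cor}\label{cor:uniform}
{\em (a)} For compact $Z\subset\Omega$, the waists of the $n$-leaves meeting
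$Z$ lie in a compact subset of $\hyp$ independent of $n$.

{\em (b)} For every $N\ge1$ there is $R(N)$ with the following property. Let
$\ell$ be an $n$-leaf within distance $n$ of $o$, and $h$ its side away from
$o$. Then
\begin{equation}\label{eq:harnack}
\inf_{z\in h}\omega_{oz}\big(p(h)\big)<N\quad\Longrightarrow\quad
\sup_{z\in h}\omega_{oz}\big(p(h)\big)\le R(N).
\end{equation}
\end{cor}

\begin{proof}
(a) For large $n$ we have $o\in X(\ell)$. By Lemma~\ref{lem:local} the vertex
$p_\ell$ is bounded, and so are $c_o^\pm(\ell)$. Apply \eqref{eq:waistbound} to
both directions of $\ell$.

(b) Take $z\in h$ with $\omega_{oz}(p(h))<N$. Let $\ell'$ be $\ell$ or a leaf
separating $o$ from $\ell$. Direct it so that the ray $oz$ crosses it where
$t\ge t(o)$. Then $c_o^+(\ell')\le N$, so
$|A_{\ell'}\cdot o|\le e^{2Q(N)}|B_{\ell'}\cdot o|$ by \eqref{eq:ratio} and
\eqref{eq:waistbound}.

Leaves within distance $\rho$ of $o$ contribute $O(1)$. For the others, the
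visual angle $\theta$ of $\ell'$ is bounded away from $\pi$. The ray makes an
angle in $[\theta/2,\theta]$ with the negative end of $\ell'$. Hence for any
$z'\in h$,
$$
|\omega_{oz'}(A_{\ell'})|+|\omega_{oz'}(B_{\ell'})|
\le2\theta e^{2Q(N)}|B_{\ell'}\cdot o|
=O\big(e^{2Q(N)}|\omega_{oz}(B_{\ell'})|\big).
$$
Summing over $\ell'$ gives $\omega_{oz'}(p(h))=O(Ne^{2Q(N)})$.
\end{proof}

\section{Crooked fundamental domains}\label{sec:domains}

We now prove the Main Theorem. It suffices to find a $\Gamma$-invariant,
locally finite family of disjoint crooked planes whose complementary components
have trivial stabilizers. Indeed, the graph dual to such a family is a tree.
The torsion-free group $\Gamma$ acts freely on its vertices, hence without
inversions. Lift a maximal subtree of the quotient graph, and take the union of
the closures of the corresponding components. This is the required polyhedron.
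Its faces come from the remaining edges, and are paired by a free basis of
$\Gamma$.

For finitely generated $\Gamma$, Theorem~\ref{thm:exist} and
Proposition~\ref{prop:drumm} already supply the family. In general we first
construct a larger family, possibly uncountable, and then thin it out.

\subsection{The limiting lamination}
Consider the space of pairs $(\ell,w)$, where $\ell$ is a geodesic meeting
$\Omega$ and $w\in\ell$. Let $\nu_n$ be the measure with an atom at
$(\ell,w_\ell)$ for each $n$-leaf, of mass equal to its width. By
Lemma~\ref{lem:local} and Corollary~\ref{cor:uniform}(a), the part of $\nu_n$
over the geodesics meeting a compact subset of $\Omega$ has bounded mass and
stays in a compact set. So a subsequence converges vaguely to a
$\Gamma$-invariant measure $\nu$ with the same two properties.

Let $\lambda$ be the support of the projection of $\nu$ to the space of
geodesics meeting $\Omega$. Its elements, again called leaves, are limits of
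$n$-leaves, and so do not cross. A leaf of positive measure is an {\em atom}.

Call $x\in\Omega$ {\em generic\/} if its orbit avoids all atoms and all
$n$-leaves. This excludes countably many geodesics. The geodesics through a
generic point form a $\nu$-null set. So, along a further subsequence, $\phi_n$
converges at generic points to a $\Gamma$-equivariant map $\phi$ with
$$
\phi(y)-\phi(x)=\int v\,d\nu .
$$
The integral is over the leaves crossing the segment from $x$ to $y$, and $v$
is the unit stem vector for this crossing with waist $w$.

Let $h$ be a side of $\ell\in\lambda$. Let $p(h)$ be the limit of $\phi(x)$ as
a generic $x\in h$ tends to a point $x_0\in\ell\cap\Omega$. The integral
formula shows that the limit exists and is independent of $x_0$. Let $p_\ell$
be the midpoint of the values for the two sides.

The pair $(h,p(h))$ is a limit of such pairs for $n$-leaves. To see this, take
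a short segment perpendicular to $\ell$ at $x_0$, with generic ends, ending at
$x\in h$. For large $n$ it crosses $n$-leaves, and the value of $\phi_n$ just
beyond the last of them is $\phi_n(x)$. Let the segment shrink slowly as
$n\to\infty$. These last leaves converge to $\ell$, since they do not cross the
$n$-leaves approximating $\ell$. Consequently \eqref{eq:harnack} holds for
every $\ell\in\lambda$ not passing through $o$.

Call $\ell\in\lambda$ {\em good\/} if it is an atom, or if every transverse
segment issuing from $\ell\cap\Omega$, on either side, has positive measure.
The other leaves pass through endpoints of gaps of the support on a countable
family of transversals. So they are countable in number and have measure zero.

Let $\ell\ne\ell'$ be good. Then $p_{\ell'}-p_\ell$ is the integral of $v$ over
the leaves between them, with half weight on $\ell$ and $\ell'$. This measure is
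not concentrated on one geodesic. By Lemma~\ref{lem:disjoint},
$$
\GG=\{\CP(\ell,p_\ell)\ :\ \ell\text{ good}\}
$$
is a $\Gamma$-invariant family of pairwise disjoint crooked planes.

\subsection{Separating compact sets}
A plane {\em separates\/} two sets if they lie in different components of its
complement.

\begin{prop}\label{prop:separate}
Let $K\subset\E$ be compact. For all but finitely many $\gamma\in\Gamma$, some
plane of $\GG$ separates $K$ from $\gamma K$.
\end{prop}

\begin{proof}
The point $o$ need not be generic. But the leaves within $\rho$ of it have
bounded total contribution, so the integral formula can be used at $o$ and
$\gamma o$ up to errors $O(1)$.

Let $\ell\in\lambda$ have sides $h'\ni o$ and $h$, and suppose that
$\HS(h,p_\ell)$ meets $K$. By \eqref{eq:halfspace},
$\inf_{z\in h}\omega_{oz}(p_\ell)$ is bounded above in terms of $K$. By
\eqref{eq:positive}, for $z\in h$,
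$$
-O(1)\le\omega_{oz}\big(p(h')\big)\le\omega_{oz}(p_\ell)
\le\omega_{oz}\big(p(h)\big).
$$
As $p(h)=2p_\ell-p(h')$, we may apply \eqref{eq:harnack}. This yields $R$,
depending only on $K$, such that
\begin{equation}\label{eq:far}
\HS(h,p_\ell)\cap K\neq\emptyset\quad\Longrightarrow\quad
\omega_{oz}(p_\ell)\le R\ \text{ for all }z\in h.
\end{equation}

Put $\omega=\omega_{o,\gamma o}$. The positive measure $\omega(v)\,\nu$ on the
leaves separating $o$ from $\gamma o$ has total mass
$\omega(u(\gamma))+O(1)$. This tends to infinity by Lemma~\ref{lem:growth}. Up
to $O(1)$, the number $\omega(p_\ell)$ is the mass before $\ell$ plus half the
mass of $\ell$. So the leaves with $\omega(p_\ell)\le R$ have mass at most
$2R+O(1)$. The same holds for those with
$\omega_{\gamma o,o}(p_\ell-u(\gamma))\le R$.

For all but finitely many $\gamma$, some good leaf lies in neither set. By
\eqref{eq:far} and its translate under $\gamma$, one of its closed crooked
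halfspaces misses $K$ and the other misses $\gamma K$.
\end{proof}

\subsection{A locally finite subfamily}
From here on we use only invariance, disjointness and
Proposition~\ref{prop:separate}. Two sets met by one plane of $\GG$ are not
separated by any plane of $\GG$. Hence, for compact $K$,
\begin{equation}\label{eq:finite}
\{\gamma\ :\ \text{some plane of $\GG$ meets both $K$ and $\gamma K$}\}
\ \text{ is finite.}
\end{equation}
Say that $\CP\in\GG$ {\em cuts\/} $\gamma$ if, for a point $q$ and all large
$j$, the points $\gamma^jq$ lie on one fixed side of $\CP$ and the points
$\gamma^{-j}q$ on the other. By \eqref{eq:finite} this is independent of $q$.

\begin{lemma}\label{lem:cut}
Every $\gamma\ne1$ is cut by some plane of $\GG$.
\end{lemma}

\begin{proof}
Let $K$ be a ball containing $q$ and $\gamma q$. Some plane separates $K$ from
$\gamma^kK$, with $k>0$. Let $U$ be its open side containing $\gamma^kK$. Both
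$U$ and $\gamma U$ contain $\gamma^{k+1}q$, and both closures miss $\gamma q$.
So they are nested. If $U\subset\gamma U$, then $\gamma^kq\in\gamma^kU$, which
is false. Thus $\gamma U\subset U$. So $\gamma^jq\in U$ for $j\ge k$, and
$\gamma^jq$ is outside the closure of $U$ for $j\le0$.
\end{proof}

For a closed ball $K$, let $\Delta(K)$ be the subgroup generated by the
finitely many $\gamma$ such that no plane of $\GG$ separates $K$ from
$\gamma K$.

\begin{lemma}\label{lem:avoid}
If $\gamma$ is not conjugate into $\Delta(K)$, then it is cut by a plane of
$\GG$ disjoint from $\Gamma K$.
\end{lemma}

\begin{proof}
The planes cutting $\gamma$ form a nonempty $\gamma$-invariant set
$\mathscr O$. It contains every plane of $\GG$ which separates two of its
members. Suppose each $\CP\in\mathscr O$ meets some $\delta K$. The coset
$\delta\Delta(K)$ depends only on $\CP$; call it the color of $\CP$.

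Suppose $\CP,\CP'\in\mathscr O$ have different colors. The planes between them,
including themselves, all meet one segment. By \eqref{eq:finite}, they meet
only finitely many translates of $K$ altogether. Choose the pair to minimize
this number, and let $\CP$ meet $\delta K$ and $\CP'$ meet $\delta'K$. Some
$\CP''\in\GG$ separates $\delta K$ from $\delta'K$, hence $\CP$ from $\CP'$.
Its color differs from that of $\CP$, say. The planes between $\CP$ and $\CP''$
miss $\delta'K$, contradicting minimality.

So there is a single color $\delta\Delta(K)$, and $\gamma$ fixes it. Then
$\delta^{-1}\gamma\delta\in\Delta(K)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:finitely}
Let $\Delta\subset\Gamma$ be a finitely generated subgroup, and let
$\GG'\subset\GG$ be invariant. There are finitely many planes of $\GG'$ whose
translates cut every element of $\Delta$ that is cut by a plane of $\GG'$.
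\end{lemma}

\begin{proof}
Fix $q\in\E$. A plane with open side $U$ defines the subset
$\{\delta\in\Delta:\delta q\in U\}$, and this subset determines which elements
of $\Delta$ it cuts. It suffices to show that finitely many subsets occur, up to
translation by $\Delta$.

Let $K$ be a ball containing $q$ and its images under a finite symmetric
generating set. If an edge of the Cayley graph at $\delta$ leaves the subset,
then the plane meets $\delta K$. So if the subset is proper and nonempty, we may
translate the plane to meet $K$. By \eqref{eq:finite}, the edges leaving the
subset then lie in a fixed finite set. They determine the subset up to
complement.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Exhaust $\E$ by closed balls $K_1\subset K_2\subset\cdots$. The groups
$\Delta_j=\Delta(K_j)$ exhaust $\Gamma$. Let $\GG_0=\GG$, and for $j\ge1$ let
$\GG_j$ consist of the planes of $\GG$ missing $\Gamma K_j$. Apply
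Lemma~\ref{lem:finitely} to $\Delta_{j+1}$ and $\GG_j$, obtaining a finite set
$\mathscr F_j\subset\GG_j$. Let $\mathscr F$ be the union of the
$\Gamma$-orbits of all the $\mathscr F_j$.

Only finitely many of these orbits meet a given ball, and each orbit is locally
finite by \eqref{eq:finite}. So $\mathscr F$ is locally finite.

Let $\gamma\ne1$, and take the least $j\ge0$ such that $\gamma$ is conjugate
into $\Delta_{j+1}$. By Lemma~\ref{lem:cut} if $j=0$, and by
Lemma~\ref{lem:avoid} otherwise, a plane of $\GG_j$ cuts $\gamma$. Hence a
plane of $\mathscr F$ cuts $\gamma$, and $\gamma$ preserves no complementary
component of $\mathscr F$. Thus $\mathscr F$ is the family sought at the
beginning of this section.
\end{proof}

\appendix
\section{Crooked planes and their disjointness}

We describe crooked planes in the form used above; compare
\cite{DG,BCDG,DGK2}. For $z\in\overline{\hyp}$ put
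$$
\W(z)=\{v\in\V\ :\ [v,x,z]\ge0\text{ for all }x\in\hyp\}.
$$
For $z\in\hyp$ this is the timelike line $\R z$. For ideal $z$ it is a closed
halfplane of $z^\perp$ bounded by $\R z$. Each nonzero vector lies in exactly
one $\W(z)$, and $z$ depends continuously on the vector.

Given a geodesic $\ell$ bounding an open halfplane $h$, and a point $p\in\E$,
the {\em crooked plane\/} and the closed {\em crooked halfspace\/} with vertex
$p$ are
$$
\CP(\ell,p)=p+\bigcup_{z\in\overline\ell}\W(z),\qquad
\HS(h,p)=p+\bigcup_{z\in\overline h}\W(z).
$$
The points of $\ell$ give the stem, and its two ends give the wings. The
complement of $\CP(\ell,p)$ has two components, whose closures are the
halfspaces of the two sides of $\ell$. These constructions commute with
orientation-preserving isometries of $\E$. By definition, if $q\in\HS(h,p)$,
then some $z\in\overline h$ satisfies
\begin{equation}\label{eq:halfspace}
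\omega_{xz}(p)\le\omega_{xz}(q)\qquad
\text{for all }x\in\overline{\hyp}\setminus\{z\}.
\end{equation}

The next lemma is a version of the disjointness criterion of \cite{DG,BCDG}.

\begin{lemma}\label{lem:disjoint}
Let $h,h'$ be disjoint open halfplanes. Suppose $p'-p$ is the integral of a
positive measure on stem vectors, for crossings from $h$ to $h'$ of geodesics
which have $h$ and $h'$ on opposite sides. If the measure is not concentrated
on one geodesic, then $\HS(h,p)\cap\HS(h',p')=\emptyset$.
\end{lemma}

\begin{proof}
Suppose $q-p\in\W(z)$ and $q-p'\in\W(z')$, with $z\in\overline h$ and
$z'\in\overline{h'}$. If $z\ne z'$, then \eqref{eq:halfspace} gives
$\omega_{zz'}(p')\le\omega_{zz'}(q)\le\omega_{zz'}(p)$. But
\eqref{eq:positive} gives $\omega_{zz'}(p'-p)>0$.

If $z=z'$, then $z$ is a common end of all the geodesics involved, always on the
left or always on the right. Their stem vectors therefore have nonzero inner
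products with $z$, all of one sign. So $(p'-p)\cdot z\ne0$, although $q-p$ and
$q-p'$ both lie in $z^\perp$.
\end{proof}

\end{document}
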